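\documentclass[11pt]{article}
\usepackage[letterpaper,hmargin=1in,vmargin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{hyperref}

\title{On the Combinatorial Complexity of Polytopes\\ with Few Vertices and Few Facets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\ang}[1]{\left\langle #1 \right\rangle}
\newcommand{\RE}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\lin}{\mathrm{lin}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\maketitle

\begin{abstract}
How many faces can a convex polytope have if it has at most $N$ vertices and at most $N$ facets? In constant dimension $d$, the Upper-Bound Theorem gives $O(N^{\floor{d/2}})$, using only one of the two hypotheses. The best known examples, joins of polygons, have $\Theta(N^{\floor{(d+1)/3}})$ faces. We prove that the total number of faces is $O(N^{c(d+1)})$, where $c = 1/(2 + 2\ln(3/2)) < 0.3558$. The bound holds for every polytope, with no assumption on its degeneracies or coordinates. It removes more than six sevenths of the gap between the coefficients $1/2$ and $1/3$, but does not close it. In dimensions $6$, $8$, and $11$ we determine the optimal exponent exactly.

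The proof counts pairs of faces that cross in a generic projection. The Gr\"{u}nbaum--Kalai--Sarkaria inequality for embedded simplicial complexes shows that there are many such pairs when the vertices are few. We observe that the crossing pairs in turn define an embedded complex in the polar space, so the same inequality shows that there are few such pairs when the facets are few. Comparing the two estimates yields the bound.
\end{abstract}

\bigskip
\noindent\textbf{Keywords:} Convex polytopes, combinatorial complexity, Upper-Bound Theorem, crossing lemma
\bigskip

\section{Introduction} \label{s:intro}

The size of a convex polytope can be measured by its number of vertices, by its number of facets, or by its \emph{combinatorial complexity}, the number of its faces of all dimensions. The first two quantities are the lengths of its standard descriptions, and the third is the size of its face lattice. This paper is about how far the first two control the third. Throughout, the dimension $d \ge 2$ is a constant, and asymptotic notation hides factors that depend on $d$.

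The distinction is familiar from convex approximation. A convex body of unit diameter can be approximated to Hausdorff error $\eps$ with $O(1/\eps^{(d-1)/2})$ facets, by a theorem of Dudley~\cite{Dud74}, or with that many vertices, by a theorem of Bronshteyn and Ivanov~\cite{BrI76}. As Arya, da Fonseca, and Mount~\cite{AFM17} pointed out, converting either statement into a bound on combinatorial complexity is very costly. The tool for doing so is McMullen's Upper-Bound Theorem~\cite{McM70}, by which a polytope with $N$ vertices, or with $N$ facets, has $O(N^{\floor{d/2}})$ faces. They avoided the conversion by constructing a special polytope of nearly optimal complexity, and the remaining logarithmic factor was later removed~\cite{AAFM22}. For a polytope that we are not free to design, the question remains of what can be deduced when \emph{both} counts are known to be small.

The polytopes that attain McMullen's bound have very unequal numbers of vertices and facets when $d \ge 4$ is even, so one expects the second hypothesis to help. Avis, Bremner, and Seidel~\cite{ABS97} studied polytopes having far more faces than vertices and facets together, because these are hard instances for convex hull algorithms that build the face lattice. Determining the maximum complexity of a polytope with $N$ vertices and $N$ facets is one of the open problems collected by Erickson~\cite{Eri}, who attributes the four-dimensional case to Kalai, Perles, and Stanley. The best lower bound known to us is $\Omega(N^{\floor{(d+1)/3}})$. It comes from joins of polygons, an example that we understand to be due to Seidel and Erickson.

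Work on upper bounds has concentrated on $d = 4$, where an incidence theorem of Edelsbrunner and Sharir~\cite{EdS90} gives $O(N^{4/3})$ (see~\cite{Eri,EKZ03}). For the related problem of counting bichromatic closest pairs in $\RE^3$, Cheng, Mo, and Ding~\cite{CMD26} recently obtained a near-linear bound. In general dimension, Sj\"{o}berg and Ziegler~\cite{SjZ18} studied which pairs of vertex and facet numbers occur, and Bondarenko and Poliakova~\cite{BoP26} bounded the number of flags in terms of the number of faces. We know of no published bound for our problem in which the coefficient of $d$ in the exponent is less than $1/2$. Our main result lowers it to within $0.023$ of the coefficient in the lower bound.

\begin{theorem} \label{thm:main}
A convex $d$-polytope with at most $N$ vertices and at most $N$ facets has combinatorial complexity $O(N^{c(d+1)})$, where
\[
  c ~=~ \frac{1}{2 + 2\ln(3/2)} ~=~ 0.35575\ldots
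\]
\end{theorem}

The vertices and the facets need not belong to the same polytope. Given $d$-polytopes $Q \subseteq R$ in $\RE^d$, define a \emph{contact face} to be a proper face of $R$ whose relative interior meets $Q$. Let $C_d(N)$ be the maximum number of contact faces when $Q$ has at most $N$ vertices and $R$ has at most $N$ facets, and let
\[
  \gamma_d ~=~ \limsup_{N \to \infty} \frac{\log C_d(N)}{\log N}.
\]
Theorem~\ref{thm:main} follows from the next result by taking $Q = R$.

\begin{theorem} \label{thm:contact}
For every $d \ge 2$, we have $\floor{(d+1)/3} \le \gamma_d < c\,(d+1)$. For $6 \le d \le 11$ the following upper bounds also hold. In particular, $\gamma_6 = 2$, $\gamma_8 = 3$, and $\gamma_{11} = 4$.
\[
\begin{array}{l|cccccc}
  \text{dimension } d                    & 6 & 7   & 8 & 9     & 10   & 11 \\ \hline
  \text{Upper-Bound Theorem}             & 3 & 3   & 4 & 4     & 5    & 5  \\
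  \text{our upper bound on } \gamma_d    & 2 & 8/3 & 3 & 36/11 & 15/4 & 4  \\
  \text{joins of polygons}               & 2 & 2   & 3 & 3     & 3    & 4
\end{array}
\]
\end{theorem}

The lower bounds have $Q = R$, so the three exact exponents are also those of the problem for a single polytope. Along the way we obtain an inequality among individual face numbers. Let $f_i$ denote the number of $i$-dimensional faces.

\begin{theorem} \label{thm:three}
For $1 \le j \le d$, every convex $d$-polytope satisfies
\[
  f_{j-1}^{\,j+1} ~=~ O\big( f_0^{\,j(j-1)} \, f_{d-1}^{\,d+1-j} \big).
\]
If $(d+1)/j$ is an odd integer, this is attained up to a constant factor by arbitrarily large polytopes.
\end{theorem}

Our method is to project to $\RE^{2j-2}$ and count crossing pairs of $(j-1)$-simplices in two ways. Bounding crossings from below by a crossing lemma and from above by convexity is the plan of Dey's bound on planar $k$-sets~\cite{Dey98}. Our one deep ingredient is the Gr\"{u}nbaum--Kalai--Sarkaria inequality, proved by Adiprasito~\cite{Adi18}, from which the lower estimate follows by standard random sampling. For the upper estimate we apply the same inequality in the polar of a section of $R \times R$. This step builds on the principle that faces preserved by a projection form an embedded complex, as used by Sanyal~\cite{San09} and by R\"{o}rig and Sanyal~\cite{RoS12}, following Ziegler~\cite{Zie04}. What is new here is the application of this principle to crossing pairs, and the resulting self-dual system of inequalities.

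Section~\ref{s:prelim} replaces faces by simplices and states the embedding inequality. Section~\ref{s:cross} contains the two estimates on crossings and the proof of Theorem~\ref{thm:three}. In Section~\ref{s:count} we combine the estimates to prove Theorem~\ref{thm:contact}, and in Section~\ref{s:conclusion} we discuss the remaining gap.

\section{Geometric Preliminaries} \label{s:prelim}

Let $Q \subseteq R$ be $d$-polytopes in $\RE^d$, and place the origin in the interior of $Q$. The \emph{polar} of $R$ is
\[
  R^* ~=~ \{ y \in \RE^d : \ang{x,y} \le 1 \text{ for all } x \in R \}.
\]
It is a polytope with the origin in its interior, and its vertices correspond to the facets of $R$. Each nonempty proper face $F$ of $R$ has a \emph{dual face} $F^*$, consisting of the points $y \in R^*$ with $\ang{x,y} = 1$ for all $x \in F$. Distinct faces have distinct duals.

All simplicial complexes are finite and geometric, and they include the empty simplex. The \emph{size} of a simplex is its number of vertices. For a nonempty set $X$, let $\lin(X)$ be the linear subspace parallel to its affine hull. Fix triangulations $\Delta$ of $\partial Q$ and $\Delta^*$ of $\partial R^*$ that use no new vertices (for example, pulling triangulations). Our first lemma represents each contact face by one simplex from each triangulation.

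\begin{lemma} \label{lem:rep}
There are injective maps $\sigma$ and $\sigma^*$ from the set of contact faces to $\Delta$ and $\Delta^*$, respectively, such that $\ang{x,y} = 1$ whenever $x \in \sigma(F)$ and $y \in \sigma^*(F)$ for the same face $F$. Moreover, $\ang{x,y} \le 1$ whenever $x$ lies in a simplex of $\Delta$ and $y$ in a simplex of $\Delta^*$.
\end{lemma}

\begin{proof}
Let $F$ be a contact face. A hyperplane supporting $R$ along $F$ also supports $Q$, so $F \cap Q$ is a proper face of $Q$. Let $\sigma(F)$ be any simplex of $\Delta$ that lies in $F \cap Q$ and has the same dimension. Since the convex set $F \cap Q$ meets the relative interior of $F$, its own relative interior lies in that of $F$. The same is then true of $\sigma(F)$, and so $\sigma(F)$ determines $F$. Similarly, let $\sigma^*(F)$ be any simplex of $\Delta^*$ that lies in $F^*$ and has the same dimension. It determines $F^*$, and hence $F$. The claims about inner products follow from the definitions of $R^*$ and $F^*$.
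\end{proof}

Our upper bounds use only the conclusions of this lemma and the fact that each of $\Delta$ and $\Delta^*$ triangulates the boundary of a polytope with the origin in its interior. These properties are symmetric in $(\Delta,\sigma)$ and $(\Delta^*,\sigma^*)$. Therefore, the lemmas below remain true when starred and unstarred objects are exchanged.

For a nonempty family $\FF$ of contact faces and an integer $j \ge 0$, let $n_j(\FF)$ be the number of simplices of size \emph{at most} $j$ that are faces of $\sigma(F)$ for some $F \in \FF$. Define $n^*_j(\FF)$ likewise, using $\sigma^*$. We omit $\FF$ when it is clear. If $\Delta$ has at most $N$ vertices, then
\begin{equation} \label{eq:shadow}
  n_0 = 1, \qquad n_j \le n_{j+1}, \qquad n_j \le (N+1)^j, \qquad\text{and}\qquad |\FF| \le n_j \le 2^d |\FF| \text{ for } j \ge d.
\end{equation}

Next we state the embedding inequality. For $j = 2$ it is the familiar bound on the number of edges of a planar graph. In general it is a consequence of the Lefschetz theorem for triangulated spheres~\cite{Adi18}, of which further proofs are given in~\cite{APP21,KaX23}.

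\begin{lemma}[Gr\"{u}nbaum--Kalai--Sarkaria inequality; Adiprasito~\cite{Adi18}] \label{lem:gks}
Let $j \ge 1$. If a simplicial complex in $\RE^{2j-2}$ has $T$ simplices of size $j$ and $U$ simplices of size $j-1$, then $T \le (j+1)\,U$.
\end{lemma}

It follows that the small simplices of an embedded complex account for a constant fraction of all its simplices.

\begin{lemma} \label{lem:half}
Let $1 \le s \le d$. If a simplicial complex in $\RE^{2s}$ has $M$ simplices of size at most $s$, then it has $O(M)$ simplices in total.
\end{lemma}

\begin{proof}
No simplex has size greater than $2s+1$. For $j \ge s+1$ we may regard the complex as lying in $\RE^{2j-2}$. Apply Lemma~\ref{lem:gks} for $j = s+1, \ldots, 2s+1$ in turn.
\end{proof}

Finally, we recall the lower bound. The \emph{join} of two polytopes is the convex hull of copies placed in skew affine subspaces. Its dimension is one more than the sum of their dimensions, and its faces are the joins of their (possibly empty or improper) faces. In particular, the numbers of vertices add, and so do the numbers of facets. Let $k = \floor{(d+1)/3}$. The join of $k$ copies of an $m$-gon and $d+1-3k$ points is a $d$-polytope with at most $km+2$ vertices, at most $km+2$ facets, and at least $m^k$ faces. Hence $\gamma_d \ge \floor{(d+1)/3}$.

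\section{Crossing Pairs} \label{s:cross}

Throughout this section, fix an integer $j$ with $1 \le j \le d$. Choose a linear map $\pi : \RE^d \to \RE^{2j-2}$ that is injective on every subspace of dimension at most $2j-2$ spanned by differences of vertices of $\Delta$. There are finitely many such subspaces, so a generic linear map will do.

Two simplices $\tau, \tau' \in \Delta$ of size $j$ \emph{cross} if their $2j$ vertices are distinct and affinely independent, and the images of their relative interiors under $\pi$ intersect. An ordered pair $(F,F')$ of contact faces is a \emph{crossing pair} if some face of $\sigma(F)$ crosses some face of $\sigma(F')$. The main result of this section bounds the number of crossing pairs, which are defined through the vertices, in terms of the facets alone.

\begin{lemma}[Polar bound on crossings] \label{lem:upper}
Let $\FF$ be a nonempty family of contact faces, and let $s = d+1-j$. The number of crossing pairs in $\FF \times \FF$ is
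\[
  O\Big( \sum_{i=0}^{s} n^*_i(\FF) \, n^*_{s-i}(\FF) \Big).
\]
\end{lemma}

To prove this, we turn the crossing pairs into simplices of a complex in $\RE^{2s}$. For $\rho, \rho' \in \Delta^*$, define
\[
  \rho * \rho' ~=~ \conv\big( (\rho \times \{0\}) \cup (\{0\} \times \rho') \big) ~\subset~ \RE^d \times \RE^d.
\]
The cones over the simplices of $\Delta^*$ form a simplicial fan, and the cones over the simplices $\rho * \rho'$ form the product of this fan with itself. Thus the simplices $\rho * \rho'$ form a simplicial complex. (It triangulates the boundary of the polar of $R \times R$.) Let $\Gamma$ be the subcomplex consisting of the simplices $\sigma^*(F) * \sigma^*(F')$, for all crossing pairs $(F,F') \in \FF \times \FF$, together with their faces. Also define the subspace
\[
  L ~=~ \{ (x,x') \in \RE^d \times \RE^d : \pi(x) = \pi(x') \}.
\]

\begin{lemma} \label{lem:embed}
If $\FF \times \FF$ contains a crossing pair, then $\dim L = 2(d+1-j)$, and the orthogonal projection onto $L$ is injective on the union of the simplices of $\Gamma$.
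\end{lemma}

\begin{proof}
Let $(F,F')$ be any crossing pair in $\FF \times \FF$, with crossing simplices $\tau \subseteq \sigma(F)$ and $\tau' \subseteq \sigma(F')$. By affine independence, $\lin(\tau) + \lin(\tau')$ has dimension $2j-2$. It is spanned by differences of vertices, so $\pi$ maps it onto $\RE^{2j-2}$. Hence the linear map $(x,x') \mapsto \pi(x - x')$, whose kernel is $L$, maps $E = \lin(\tau) \times \lin(\tau')$ onto $\RE^{2j-2}$. It follows that
\[
  \dim L ~=~ 2d - (2j-2) \qquad\text{and}\qquad L + E ~=~ \RE^d \times \RE^d.
\]

Now let $z \in \sigma^*(F) * \sigma^*(F')$, and let $w$ be a point of any simplex of $\Gamma$ having the same projection onto $L$. That is, $w - z$ is orthogonal to $L$. By Lemma~\ref{lem:rep}, every $p \in \tau \times \tau'$ satisfies
\[
  \ang{p,z} ~=~ 1 \qquad\text{and}\qquad \ang{p,w} ~\le~ 1.
\]
Thus the linear function $p \mapsto \ang{p, w-z}$ is nonpositive on $\tau \times \tau'$. Because $\tau$ and $\tau'$ cross, $L$ contains a relative interior point of $\tau \times \tau'$, and the function vanishes at that point. It therefore vanishes on all of $\tau \times \tau'$, which implies that $w - z$ is orthogonal to $E$. Since $L + E$ is the whole space, $w = z$.
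\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
We may assume that there is a crossing pair. By Lemma~\ref{lem:embed}, $\Gamma$ projects to an isomorphic complex in a space of dimension $2s$. Each simplex of $\Gamma$ of size at most $s$ has the form $\rho * \rho'$, where $\rho$ is counted by $n^*_i$ and $\rho'$ by $n^*_{s-i}$ for some $i$. By Lemma~\ref{lem:half}, $\Gamma$ has $O(\sum_i n^*_i n^*_{s-i})$ simplices in total. Since $\sigma^*$ is injective, distinct crossing pairs give distinct simplices of $\Gamma$.
\end{proof}

The complementary lower bound is a higher-dimensional form of the crossing lemma~\cite{ACNS82}. Such consequences of embedding inequalities are well known (see, e.g.,~\cite{DeP98,Adi18}). We prove the version that we need, which allows affine dependencies among the vertices of $\Delta$.

\begin{lemma} \label{lem:lower}
Consider a set of $T$ simplices of $\Delta$ of size $j$, having altogether at most $U$ faces of size $j-1$, where $U \ge 1$. If $T \ge 2(j+1)U$, then $\Omega(T^{j+1}/U^j)$ pairs of these simplices cross.
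\end{lemma}

\begin{proof}
First consider any subset of the simplices of which no two cross. We claim that $\pi$ is injective on their union. Suppose that $\pi(x) = \pi(x')$ for distinct points $x$ and $x'$ of the union, and let $\tau$ and $\tau'$ be the simplices of $\Delta$ containing these points in their relative interiors. Both have size at most $j$. The map $\pi$ is not injective on $\lin(\tau \cup \tau')$, so this subspace has dimension at least $2j-1$. This forces $\tau$ and $\tau'$ to have $2j$ distinct, affinely independent vertices between them. They are therefore members of the subset, and they cross, a contradiction. This proves the claim, and so Lemma~\ref{lem:gks} applies to the complex generated by the subset.

Let $X$ be the number of unordered pairs of the given simplices that cross. Keep each vertex of $\Delta$ independently with probability $p = 2(j+1)U/T \le 1$, and keep a simplex if all its vertices are kept. Then discard one simplex from each surviving pair that crosses. Applying Lemma~\ref{lem:gks} to what remains and taking expectations, we obtain
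\[
  p^j T - p^{2j} X ~\le~ (j+1)\,p^{j-1} U ~=~ \frac{p^j T}{2}.
\]
Therefore $X \ge T/(2p^j) = \Omega(T^{j+1}/U^j)$.
\end{proof}

The two bounds already suffice for our inequality on face numbers.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let $Q = R$ be the given polytope, and let $\FF$ be the family of its $(j-1)$-faces. Put $T = f_{j-1}$, $U = f_0^{\,j-1}$, and $s = d+1-j$. We must show that $T^{j+1}/U^j = O(f_{d-1}^{\,s})$. The simplices $\sigma(F)$, for $F \in \FF$, are $T$ distinct simplices of size $j$. If $T \ge 2(j+1)U$, the assertion follows from Lemmas~\ref{lem:upper} and~\ref{lem:lower}, since $n^*_i = O(f_{d-1}^{\,i})$. Otherwise $T^{j+1}/U^j = O(T)$, and $T \le f_{d-1}^{\,s}$ because each $(j-1)$-face is an intersection of $s$ facets.

For tightness, let $d+1 = j(2t+1)$, where necessarily $t \ge 1$. Take the join of $j$ copies of the Cartesian product of $t$ $m$-gons. It has dimension $d$, with $f_0 = j m^t$, $f_{d-1} = jtm$, and $f_{j-1} \ge m^{tj}$. Both sides of the inequality are thus $\Theta(m^{tj(j+1)})$.
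\end{proof}

\section{Bounding the Combinatorial Complexity} \label{s:count}

Theorem~\ref{thm:three} by itself is too weak for our main result. Its proof considers only crossings of entire faces, and it bounds $n_{j-1}$ and $n^*_i$ by the number of all subsets of the given size. We will instead use crossings of every size at once and keep track of the actual growth rates of the numbers $n_j$ and $n^*_j$. The following lemma records the outcome in a single concave function.

\begin{lemma} \label{lem:profile}
There is a concave, nondecreasing function $h$ on $[0,\infty)$, linear between consecutive integers, with the following properties:
\begin{enumerate}
\item $h(0) = 0$, $h(t) \le t$ for all $t$, and $h(t) = \gamma_d$ for $t \ge d$.
\item For every integer $j \ge 1$ such that $h(j) > h(j-1)$,
\begin{equation} \label{eq:profile}
  2\gamma_d ~\le~ j\,h(j-1) - (j-1)\,h(j) + 2\,h\Big( \frac{d+1-j}{2} \Big).
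\end{equation}
\end{enumerate}
\end{lemma}

To pass from crossing simplices to crossing pairs of faces, we need many simplices to be shared by close to the average number of faces. We arrange this by passing to a subfamily. Assume that $Q$ has at most $N$ vertices, that $R$ has at most $N$ facets, and that the set $\FF_0$ of contact faces is nonempty. Let $A = \lceil \log_2 (N+1) \rceil$, and note that $A \ge 2$. Given a family $\FF$, call a simplex counted by $n_j(\FF)$ \emph{$j$-heavy} if it is a face of $\sigma(F)$ for at least $|\FF|/(A\, n_j(\FF))$ members $F \in \FF$. Heavy simplices of $\Delta^*$ are defined in the same way.

\begin{lemma} \label{lem:regular}
There is a family $\FF \subseteq \FF_0$ with $|\FF| = \Omega(|\FF_0|)$ such that, for $1 \le j \le d$, at least $n_j(\FF)/4$ simplices of $\Delta$ and at least $n^*_j(\FF)/4$ simplices of $\Delta^*$ are $j$-heavy.
\end{lemma}

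\begin{proof}
Let $\Pi(\FF) = \prod_{j=1}^{d} n_j(\FF)\, n^*_j(\FF)$, and choose a nonempty $\FF \subseteq \FF_0$ that maximizes $|\FF|^A / \Pi(\FF)$. By~\eqref{eq:shadow}, every value of $\Pi$ lies between $1$ and $2^{A d(d+1)}$. Comparing $\FF$ with $\FF_0$ therefore gives $|\FF| \ge |\FF_0| / 2^{d(d+1)}$.

Fix $j$, and obtain $\FF'$ from $\FF$ by deleting each $F$ for which $\sigma(F)$ has a face of size at most $j$ that is not $j$-heavy. At most $|\FF|/A$ members are deleted. By maximality,
\[
  \frac{\Pi(\FF')}{\Pi(\FF)} ~\ge~ \Big( \frac{|\FF'|}{|\FF|} \Big)^{A} ~\ge~ \Big( 1 - \frac{1}{A} \Big)^{A} ~\ge~ \frac{1}{4}.
\]
No factor of $\Pi$ increases on passing to a subfamily, so $n_j(\FF') \ge n_j(\FF)/4$. Every simplex counted by $n_j(\FF')$ is $j$-heavy for $\FF$. The argument for $\Delta^*$ is identical.
\end{proof}

For this family, the two estimates of Section~\ref{s:cross} can be compared directly.

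\begin{lemma} \label{lem:compare}
Let $\FF$ be the family of Lemma~\ref{lem:regular}, let $1 \le j \le d$, and let $s = d+1-j$. If $n_j \ge 16(j+1)\, n_{j-1}$, then
\[
  |\FF|^2 ~=~ O\bigg( A^2 \cdot \frac{n_{j-1}^{\,j}}{n_j^{\,j-1}} \cdot \sum_{i=0}^{s} n^*_i \, n^*_{s-i} \bigg).
\]
The same holds with starred and unstarred quantities exchanged.
\end{lemma}

\begin{proof}
The number of $j$-heavy simplices of $\Delta$ of size exactly $j$ is at least
\[
  \frac{n_j}{4} - n_{j-1} ~\ge~ \frac{n_j}{8} ~\ge~ 2(j+1)\,n_{j-1},
\]
and they have at most $n_{j-1}$ faces of size $j-1$. By Lemma~\ref{lem:lower}, $\Omega(n_j^{\,j+1}/n_{j-1}^{\,j})$ pairs of them cross. Each such pair gives rise to at least $(|\FF|/(A n_j))^2$ crossing pairs $(F,F') \in \FF \times \FF$, and each $(F,F')$ arises from at most $4^d$ pairs of simplices. So the number of crossing pairs in $\FF \times \FF$ is
\[
  \Omega\bigg( \frac{|\FF|^2}{A^2} \cdot \frac{n_j^{\,j-1}}{n_{j-1}^{\,j}} \bigg).
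\]
Now apply Lemma~\ref{lem:upper}. The last assertion follows from the symmetry noted after Lemma~\ref{lem:rep}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:profile}]
Choose a sequence of pairs $Q \subseteq R$ with $N \to \infty$ and $\log_N |\FF_0| \to \gamma_d$. For each pair, take the family $\FF$ of Lemma~\ref{lem:regular}, so that $\log_N |\FF| \to \gamma_d$ as well. By~\eqref{eq:shadow}, after passing to a subsequence the limits
\[
  a_j ~=~ \lim \log_N n_j \qquad\text{and}\qquad a^*_j ~=~ \lim \log_N n^*_j
\]
exist for all $j \ge 0$. They lie between $0$ and $\min(j,\gamma_d)$, and they equal $\gamma_d$ for $j \ge d$. Let $h$ be the least concave function on $[0,\infty)$ with $h(j) \ge \max(a_j, a^*_j)$ for all $j$. Then $h(t) \le \min(t,\gamma_d)$, and Property~1 follows. Also, $h$ is nondecreasing and piecewise linear, and each of its breakpoints is an integer $k \le d$ at which $h(k) = \max(a_k,a^*_k)$.

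To prove Property~2, suppose that $h(j) > h(j-1)$. Let $k \ge j$ be the right endpoint of the maximal linear piece of $h$ containing $[j-1,j]$. This is a breakpoint, and by symmetry we may assume that $h(k) = a_k$. Since $a_{k-1} \le h(k-1) < a_k$, the hypothesis of Lemma~\ref{lem:compare} holds for the index $k$ once $N$ is large. Taking logarithms and limits, and writing $s = d+1-k$, we obtain
\[
  2\gamma_d
  ~\le~ k\, a_{k-1} - (k-1)\, a_k + \max_{0 \le i \le s} (a^*_i + a^*_{s-i})
  ~\le~ k\, h(k-1) - (k-1)\, h(k) + 2\, h(s/2),
\]
where the last step uses concavity. The quantity $k\,h(k-1) - (k-1)\,h(k)$ is the value at $0$ of the line extending this piece of $h$, so it is unchanged when $k$ is replaced by $j$. Finally, $h(s/2) \le h((d+1-j)/2)$ by monotonicity. This gives~\eqref{eq:profile}.
\end{proof}

No geometry remains. We solve the inequalities~\eqref{eq:profile} by passing to the Legendre transform of $h$, for which they become a differential inequality.

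\begin{lemma} \label{lem:solve}
For every $d \ge 2$, we have $\gamma_d < c\,(d+1)$.
\end{lemma}

\begin{proof}
Let $\mu = 2c = 1/(1+\ln(3/2))$, and suppose to the contrary that $2\gamma_d \ge \mu(d+1)$. For $\lambda > 0$, define
\[
  g(\lambda) ~=~ \max_{t \ge 0} \, \big( h(t) - \lambda t \big).
\]
This function is continuous, piecewise linear, and nonnegative, and $g(1) = 0$ by Property~1. Let $\beta_j = h(j) - h(j-1)$. These slopes are nonincreasing and eventually zero. If $\beta_j > 0$, then by concavity
\[
  g(\beta_j) ~=~ h(j) - j\beta_j ~=~ j\,h(j-1) - (j-1)\,h(j).
\]
Since $h(t) \le g(\mu) + \mu t$ for all $t$, inequality~\eqref{eq:profile} gives $\mu(d+1) \le g(\beta_j) + 2g(\mu) + \mu(d+1-j)$. That is,
\begin{equation} \label{eq:slope}
  \mu j ~\le~ g(\beta_j) + 2 g(\mu) \qquad\text{whenever } \beta_j > 0.
\end{equation}
We have $\beta_1 > 0$ because $\gamma_d > 0$, and $g(\beta_1) = 0$. So the case $j = 1$ shows that $g(\mu) > 0$.

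If $\beta_{j+1} < \lambda < \beta_j$, the maximum defining $g(\lambda)$ is attained at $t = j$, so $g'(\lambda) = -j$ and $g(\lambda) > g(\beta_j)$. If $\lambda > \beta_1$, then $g(\lambda) = g'(\lambda) = 0$. Using~\eqref{eq:slope} in the first case and $g(\mu) > 0$ in the second, we find that
\[
  -\mu\, g'(\lambda) ~<~ g(\lambda) + 2 g(\mu)
\]
for all but finitely many $\lambda > 0$. Dividing and integrating over $[\mu,1]$ yields
\[
  \ln \frac{3}{2}
  ~=~ \ln \frac{g(\mu) + 2g(\mu)}{g(1) + 2g(\mu)}
  ~=~ \int_{\mu}^{1} \frac{-g'(\lambda)}{g(\lambda) + 2g(\mu)} \, d\lambda
  ~<~ \frac{1-\mu}{\mu}
  ~=~ \ln \frac{3}{2},
\]
a contradiction.
\end{proof}

In low dimensions, one or two instances of~\eqref{eq:profile} give sharper bounds.

\begin{lemma} \label{lem:small}
We have $\gamma_6 \le 2$, $\gamma_7 \le 8/3$, $\gamma_8 \le 3$, $\gamma_9 \le 36/11$, $\gamma_{10} \le 15/4$, and $\gamma_{11} \le 4$.
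\end{lemma}

\begin{proof}
Write $\gamma = \gamma_d$ and $h_j = h(j)$, and let $I_j$ denote inequality~\eqref{eq:profile}. If $\gamma > j-1$, then $h_{j-1} < \gamma$, so $h_j > h_{j-1}$ by concavity and $I_j$ holds. Hence, if one of the asserted bounds failed, all the inequalities used in the corresponding row below would be valid. Recall that $2h(i + 1/2) = h_i + h_{i+1}$.
\[
\begin{array}{r|ll|l}
  d & \multicolumn{2}{c|}{\text{inequalities used}} & \text{consequence} \\ \hline
  6  & I_2\colon 2\gamma \le 2h_1 + h_3 & & 2\gamma \le 2 + \gamma \\
  7  & I_2\colon 2\gamma \le 2h_1 - h_2 + 2h_3 & I_3\colon 2\gamma \le 4h_2 - h_3 & 6\gamma \le 16 \\
  8  & I_3\colon 2\gamma \le 3h_2 & & 2\gamma \le 6 \\
  9  & I_3\colon 2\gamma \le 3h_2 - h_3 + h_4 & I_4\colon 2\gamma \le 6h_3 - 3h_4 & 14\gamma \le 36 + 3\gamma \\
  10 & I_3\colon 2\gamma \le 3h_2 - 2h_3 + 2h_4 & I_4\colon 2\gamma \le 5h_3 - 2h_4 & 4\gamma \le 15 \\
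  11 & I_3\colon 2\gamma \le 3h_2 - 2h_3 + h_4 + h_5 & I_4\colon 2\gamma \le 4h_3 - h_4 & 6\gamma \le 12 + 3\gamma
\end{array}
\]
For $d = 7, 9, 10, 11$, we form the combinations $I_2 + 2I_3$, $6I_3 + I_4$, $I_3 + I_4$, and $2I_3 + I_4$, respectively. The last column then follows from $h_i \le \min(i,\gamma)$. In each row it gives the asserted bound.
\end{proof}

Lemmas~\ref{lem:solve} and~\ref{lem:small}, together with the example at the end of Section~\ref{s:prelim}, prove Theorem~\ref{thm:contact}. Because the inequality in Lemma~\ref{lem:solve} is strict, $C_d(N) = O(N^{c(d+1)})$, and Theorem~\ref{thm:main} follows. Having treated two polytopes rather than one, we also obtain a statement about matrices.

\begin{corollary} \label{cor:matrix}
For fixed $r \ge 3$, a nonnegative $N \times N$ matrix of rank $r$ has $O(N^{cr})$ inclusion-maximal all-zero submatrices.
\end{corollary}

\begin{proof}
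Zero rows belong to every maximal all-zero submatrix, so we may delete them, changing the count by $O(1)$. Scale the other rows to have sum $1$. Their convex hull $Q$ has dimension $r-1$. Let $R$ be the intersection of its affine hull with the nonnegative orthant, a polytope with at most $N$ facets. If a maximal all-zero submatrix has nonempty row set $I$ and nonempty column set $J$, then the average of the rows in $I$ vanishes exactly on $J$. This point of $Q$ lies in the relative interior of a contact face, which determines $J$ and therefore $I$. So there are at most $C_{r-1}(N)$ such submatrices.
\end{proof}

\section{Conclusions and Open Problems} \label{s:conclusion}

We have shown that a $d$-polytope with at most $N$ vertices and $N$ facets has $O(N^{0.3558(d+1)})$ faces, and that joins of polygons attain the optimal exponent in dimensions $6$, $8$, and $11$. We expect that they do so in every dimension, but we have not proved this. The loss in our argument lies in the term $j\,h(j-1) - (j-1)\,h(j)$ of~\eqref{eq:profile}, which comes from the crossing lemma. If it could be replaced by $j - h(j)$, then the first $j$ with $h(j) = \gamma_d$ would give $\gamma_d \le (d+1)/3$. This suggests asking whether every $d$-polytope satisfies
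\[
  f_{j-1}^{\,3} ~=~ O\big( f_0^{\,j} \, f_{d-1}^{\,d+1-j} \big) \qquad\text{for } 1 \le j \le d.
\]
For $j = 1$ this follows from the Upper-Bound Theorem, and for $j = 2$ it is Theorem~\ref{thm:three}. Polarity gives the cases $j = d$ and $j = d-1$. Lemma~\ref{lem:lower} holds for every generic projection and makes no use of convexity, so there may be room to improve it by adapting the projection to the polytope.

Two further questions remain. First, we have counted faces, and our proof does not bound the number of complete flags. Does the same bound hold for flags? Second, what is the maximum combinatorial complexity when the numbers of vertices and facets are prescribed separately? The tight cases of Theorem~\ref{thm:three} suggest that joins of products of polygons will be among the extremal examples.

\end{document}
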